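\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{restategeneral}{Theorem~\ref{thm:general}}
\newtheorem*{restatesandwich}{Theorem~\ref{thm:sandwich}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\pparagraph}[1]{\medskip\noindent{\bf #1}}
\newcommand{\bits}{\{-1,1\}}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\Ok}{\mathrm{Ok}}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
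\DeclareMathOperator{\artanh}{artanh}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Fooling constant-depth circuits with decaying low-order correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A distribution over $\bits^n$ is \emph{$(K,\eps)$-decaying} if, for each $k\le K$, every parity of $k$ bits has bias at most $\eps^k$. Nothing is required of longer parities. We show that every such distribution fools circuits of size $S$ and depth $d$ with error $\delta+\eps\cdot O(\log S)^{d-1}$, once $K\ge(\log S)^{O(d)}\log(1/\delta)$ and $1/\eps\ge(\log S)^{O(d)}$. In particular, for polynomial-size circuits of any fixed depth, both $K$ and $1/\eps$ may be polylogarithmic in $n$. The case $\eps=0$ is Braverman's theorem, and the case $K=n$ follows from Tal's bound on Fourier growth. Our result gives a true replacement for Aaronson's refuted Generalized Linial--Nisan conjecture, and it covers the Forrelation distribution for which that conjecture was made. It also shows that $\AC$ has sandwiching polynomials whose degree and Fourier growth are both polylogarithmic.

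The proof replaces the Fourier truncation in Braverman's argument by an approximator obtained from analytic continuation of the noise operator. Its main new ingredient is a coupling that controls products of noisy circuits at complex noise rates.
\end{abstract}

\section{Introduction}

The class $\AC(S,d)$ consists of the functions $f:\bits^n\to\{0,1\}$ computed by depth-$d$ circuits with at most $S$ {\sc And} and {\sc Or} gates of unbounded fan-in, whose inputs are literals. We assume throughout that $d\ge2$ and $S\ge\max\{n,4\}$. Showing that a given distribution looks uniform to these circuits is a basic task in derandomization, and it is a standard route to oracle separations from the polynomial hierarchy.

For many distributions, the only quantities that are easy to compute are correlations among a small number of bits. This paper asks when bounds on those correlations are enough. For $A\subseteq[n]$ we write $\chi_A(x)=\prod_{i\in A}x_i$, and for a distribution $\calD$ over $\bits^n$ we write $\wh\calD(A)=\E_\calD[\chi_A]$. The expectation $\E[f]$ is under the uniform distribution.

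\begin{definition}[Fooling and decay]
A distribution $\calD$ \emph{fools $f$ with error $\delta$} if $|\E_\calD[f]-\E[f]|\le\delta$. It is \emph{$(K,\eps)$-decaying} if
\[
|\wh\calD(A)|\le\eps^{|A|}\qquad\text{whenever }1\le|A|\le K.
\]
\end{definition}

\subsection{Prior work}

\pparagraph{Bounded independence.} The $(K,0)$-decaying distributions are the $K$-wise independent ones. Linial and Nisan \cite{LN90} conjectured that these fool $\AC$ for polylogarithmic $K$. This was proved for depth two by Bazzi \cite{Baz09}, with a short proof by Razborov \cite{Raz09}, and for every depth by Braverman \cite{Bra10}. Improvements by Tal \cite{Tal17} and by Harsha and Srinivasan \cite{HS19} give error $\delta$ with $K=(\log S)^{O(d)}\log(1/\delta)$.

These results extend to $\eps=o(1/n)$, since the argument of \cite{AGM03} then places a $(K,\eps)$-decaying distribution statistically close to a $K$-wise independent one. No reduction of that kind can reach $\eps=\omega(1/\sqrt n)$. By Chebyshev's inequality, independent bits of mean $\eps$ are then at distance $1-o(1)$ from every pairwise independent distribution.

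\pparagraph{The Generalized Linial--Nisan conjecture.} Aaronson \cite{Aar10} conjectured that it is enough for every conjunction of $n^{\Omega(1)}$ literals to have its uniform probability up to a factor $1\pm n^{-\Omega(1)}$. His goal was to prove that the Forrelation distribution fools $\AC$, and so to separate $\mathsf{BQP}$ from $\mathsf{PH}$ by an oracle. He later refuted the conjecture at depth three \cite{Aar11}. Alekseev et al.~\cite{AGG+25} refuted it for DNFs. They proposed a substitute notion, local couplings, and proved that it fools DNFs and decision lists. These counterexamples left open whether some other bound on low-order correlations, weak enough to hold for Forrelation, suffices at every depth.

\pparagraph{Fourier growth.} Tal \cite{Tal17} proved that the absolute values of the level-$k$ Fourier coefficients of any $f\in\AC(S,d)$ sum to at most $O(\log S)^{(d-1)k}$. It follows at once that $(n,\eps)$-decaying distributions fool $\AC$ for suitable $\eps=1/\polylog(S)$. Raz and Tal \cite{RT22} combined Tal's bound with a random walk argument, in the style of \cite{CHHL19}, to show that a variant of Forrelation fools $\AC$. This gave the oracle separation. Both arguments need global information about the distribution: the first needs correlations of all orders, and the second needs a decomposition into small independent steps.

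\subsubsection{The obstacle to combining these results}

Braverman's theorem sandwiches $f$ between polynomials of degree $K$ that are within $2^{-K/\polylog(S)}$ of $f$ on average. Each Fourier coefficient of such a polynomial is therefore that close to the corresponding coefficient of $f$. But level $k$ has about $n^k$ coefficients, so Tal's bound transfers to the polynomial only on the levels below $K/\polylog(S)$. The remaining levels are uncontrolled. Asking for a smaller error does not help, because the degree increases in proportion.

\subsection{Our main result: geometric decay at low orders suffices}

\begin{theorem}[Decaying distributions fool $\AC$]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $0<\delta\le1/2$, and let the integer $K$ and the real number $\eps\ge0$ satisfy
\begin{equation}\label{eq:params}
K\ge(\log S)^{Cd}\log(1/\delta),\qquad \eps\le(\log S)^{-Cd}.
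\end{equation}
Then every $(K,\eps)$-decaying distribution fools every $f\in\AC(S,d)$ with error $\delta+\eps\cdot O(\log S)^{d-1}$.
\end{theorem}

In the parameter regime of Aaronson's conjecture, this says that $(n^{\Omega(1)},n^{-\Omega(1)})$-decay fools constant-depth circuits of size $2^{n^{o(1)}}$. We have not seen this repair of the conjecture proposed before. To our knowledge it was unknown even for polynomial-size circuits with $K=n^{1/10}$ and $\eps=n^{-1/4}$.

Both conditions in \eqref{eq:params} are needed, up to the exponents. Polynomial-size $\AC$ contains parity and majority on polylogarithmically many bits. Fixing the parity of $K+1$ bits gives a $(K,0)$-decaying distribution that this parity detects. Independent bits of mean $\eps$ form an $(n,\eps)$-decaying distribution that a majority of about $1/\eps^2$ bits detects. Thus $(K(n),\eps(n))$-decay guarantees error $o(1)$ against all polynomial-size constant-depth circuits \emph{if and only if} $K$ and $1/\eps$ both grow faster than every power of $\log n$. We have not optimized $C$.

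\pparagraph{Our most general results.} We derive Theorem~\ref{thm:main} from a statement that determines the acceptance probability itself, to an accuracy that is not limited by $\eps$. Let $f^{\le K}$ be the Fourier expansion of $f$ truncated at degree $K$.

\begin{theorem}[Informal statement]\label{thm:general}
Under a decaying distribution, a circuit $f$ and its truncation $f^{\le K}$ have the same expectation up to error $2^{-K/(\log S)^{O(d)}}$.
\end{theorem}

By duality this yields a structural result that contains Braverman's sandwiching theorem.

\begin{theorem}[Informal statement]\label{thm:sandwich}
Every $f\in\AC(S,d)$ has $\delta$-sandwiching polynomials of degree $(\log S)^{O(d)}\log(1/\delta)$ whose level-$k$ Fourier $\ell_1$ norm is at most $(\log S)^{O(dk)}$ for every $k\ge1$.
\end{theorem}

Section~\ref{sec:statements} contains the formal statements, together with applications to signs of Gaussian vectors, to the Nisan--Wigderson generator, and to random submatrices of quasirandom matrices.

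\section{Our approach}

\subsection{Sketch of Braverman's analysis}

Braverman starts with a low-degree polynomial $q$ that equals $f$ except on a rare set of inputs. This set is recognized by a small circuit $\Err$, and on it $q$ may be very large. To damp the large values, he multiplies $q$ by a low-degree approximation $\Ok-\Delta$ to the circuit $\Ok=1-\Err$. The polynomial
\[
P=1-\big(1-q\cdot(\Ok-\Delta)\big)^2
\]
lies below $f+\Err$, and it differs from $f\cdot\Ok$ by terms that are linear or quadratic in the remainder $\Delta$. Bounded independence moves $\E_\calD[P]$ to the uniform distribution. There the remainder terms are negligible if the approximation is the Fourier truncation of Linial, Mansour and Nisan \cite{LMN93}.

\subsection{Sketch of our analysis}

We keep the form of $P$. Since $P$ has degree at most $K$, its expectation under $\calD$ equals $\Lambda(P)$, where
\[
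\Lambda(h)=\E_\calD[h^{\le K}].
\]
The functional $\Lambda$ depends only on the correlations that we control, and it takes the place of the uniform expectation. It is not positive, however, so a small $L_2$ norm for $\Delta$ does not by itself bound a term such as $\Lambda(q^2\Delta^2)$. Bounding such terms is our main task.

\subsubsection{The new ingredients}

Let $T_z$ be the noise operator, let $f$ and $g$ be circuits, and consider the contribution of level $k$ to $\Lambda(T_zf\cdot T_wg)$. We bound it in two ways.

\begin{enumerate}
\item For real $z,w\in[-1,1]$, the product is an average of circuits. Fourier growth and the decay of $\calD$ give the bound $(\eps\cdot\polylog S)^k$.

\item For complex $z,w$ in a disc slightly larger than the unit disc, the product is no longer an average of circuits. We nevertheless bound its level-$k$ part by $(\polylog S)^k$ \emph{at every point of the cube}, and hence in expectation under any distribution. For this we replace each biased input bit, which the two factors share, by a coupled pair of variables with the same relevant moments. The pair shares an unbiased bit, and the bias is handed to just one of the two factors. The Cauchy--Schwarz inequality then separates the factors, and Parseval's identity removes the phases of $z$ and $w$.
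\end{enumerate}

The second bound does not decay with $k$, but the geometric mean of the two bounds does. By the three-lines theorem, $\Lambda(T_zf\cdot T_wg)$ is therefore bounded on a fairly wide complex neighborhood of $[0,1]$. We map the unit disc into this neighborhood and truncate a Taylor series, as in Barvinok's method for approximating partition functions \cite{Bar16}. This produces a low-degree approximator whose remainder is exponentially small as measured by $\Lambda$.

\section{Notation and preliminaries}

\pparagraph{Functions on the cube.} Logarithms written $\log$ are to base $2$. We identify $h:\bits^n\to\C$ with its multilinear polynomial $\sum_A\wh h(A)\chi_A$, which can be evaluated on all of $\C^n$. A product $h\cdot h'$ always means the pointwise product \emph{on the cube}, extended multilinearly afterwards. Thus $(h\cdot h')(\mu)$ need not equal $h(\mu)h'(\mu)$ when $\mu\notin\bits^n$. We write
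\[
h^{=k}=\sum_{|A|=k}\wh h(A)\chi_A,\qquad
T_zh(x)=h(zx)=\sum_kz^kh^{=k}(x),\qquad
\|h\|_{[p]}=\sum_Ap^{|A|}\,|\wh h(A)|.
\]
Since $|A|-|V|\le|A\triangle V|\le|A|+|V|$, for $0<p\le1$ we have
\begin{equation}\label{eq:mult}
\|q\cdot h\|_{[p]}\le\|q\|_{[1/p]}\,\|h\|_{[p]},\qquad
\|q^2\|_{[1/p]}\le\|q\|_{[1/p]}^2.
\end{equation}
For $\mu\in\C^n$ and $I\subseteq[n]$, the vector $\mu_I\in\C^n$ agrees with $\mu$ on $I$ and is zero elsewhere.

\pparagraph{Restrictions.} A \emph{$p$-random restriction} is a pair $\rho=(J,x)$, where $J$ contains each coordinate independently with probability $p$ and $x\in\bits^n$ is independent and uniform. The function $f|_\rho$ is obtained by fixing the coordinates outside $J$ according to $x$. We write $\DT$ for decision tree depth.

\pparagraph{Useful results about circuits.} The proof uses two results from circuit complexity. The first is Rossman's form \cite{Ros19} of H{\aa}stad's multi-switching lemma \cite{Has14}. It also follows from Theorem~1.1 of \cite{HMS23} by unfolding the circuit into a formula.

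\begin{fact}[Switching]\label{fact:switch}
There is $\lambda=\lambda(S,d)=O(\log S)^{d-1}$, with $\lambda\ge1$, such that for all $f\in\AC(S,d)$, $p\in[0,1]$ and integers $t\ge0$, a $p$-random restriction satisfies $\Pr[\DT(f|_\rho)\ge t]\le(p\lambda)^t$.
\end{fact}

The second is due to Harsha and Srinivasan \cite[Section~2.1]{HS19}, refining a lemma of Braverman \cite{Bra10}.

\begin{fact}[Probabilistic polynomials with a witness]\label{fact:ppw}
For $f\in\AC(S,d)$ and $0<\beta\le1/2$, there is a random pair $(q,\Err)$ such that $\Pr[\Err(x)=1]\le\beta$ for every $x\in\bits^n$, and every outcome satisfies the following:
\begin{itemize}
\item $q$ is a real polynomial, and $\deg q$ and $\log\max_{x\in\bits^n}|q(x)|$ are at most $(\log S)^{O(d)}\log(1/\beta)$;
\item $\Err\in\AC(\poly(S\log(1/\beta)),\,d+O(1))$;
\item $q(x)=f(x)$ whenever $\Err(x)=0$.
\end{itemize}
\end{fact}

Put $p_0=1/(8\lambda(S,d))$. We use Tal's bound in the form $\|f\|_{[p_0]}\le\sqrt2$ for $f\in\AC(S,d)$, which is reproved in Lemma~\ref{lem:tame}. For any distribution $\calD$ it gives
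\begin{equation}\label{eq:growth}
\big|\E_\calD[f^{\le K}]-\E[f]\big|\le\sqrt2\,\max_{1\le|A|\le K}\;p_0^{-|A|}\,|\wh\calD(A)|.
\end{equation}
We take $C$ large enough that $(\log S)^{-Cd}\le p_0$.

\section{Formal statements and consequences}\label{sec:statements}

\subsection{The main results}

\begin{restategeneral}
There is an absolute constant $C$ such that, if $0<\delta\le1/2$ and \eqref{eq:params} holds, then every $f\in\AC(S,d)$ and every $(K,\eps)$-decaying $\calD$ satisfy
\[
\big|\E_\calD[f]-\E_\calD[f^{\le K}]\big|\le\delta.
\]
\end{restategeneral}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:general}]
Since $\eps\le p_0$, the right side of \eqref{eq:growth} is at most $\sqrt2\,\eps/p_0=\eps\cdot O(\log S)^{d-1}$.
\end{proof}

\begin{restatesandwich}
Let $0<\delta\le1/2$, $\eps=(\log S)^{-Cd}$ and $K=\lceil(\log S)^{Cd}\log(1/\delta)\rceil$. For every $f\in\AC(S,d)$ there are real polynomials $P^-,P^+$ of degree at most $K$ such that $P^-\le f\le P^+$ on $\bits^n$ and
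\[
\|P^\pm-f^{\le K}\|_{[\eps]}\le\delta.
\]
In particular $|\E[P^\pm]-\E[f]|\le\delta$, and $\sum_{|A|=k}|\wh{P^\pm}(A)|\le2(\log S)^{Cdk}$ for all $k$.
\end{restatesandwich}

\begin{proof}[Proof of Theorem~\ref{thm:sandwich} assuming Theorem~\ref{thm:general}]
Minimizing $\E_\calD[f-f^{\le K}]$ over $(K,\eps)$-decaying distributions is a feasible linear program, and its value is at least $-\delta$. By duality there is a real polynomial $c$ of degree at most $K$ with
\[
c\le f-f^{\le K}\ \text{ on }\bits^n,\qquad
\wh c(\emptyset)-\sum_{A\ne\emptyset}\eps^{|A|}\,|\wh c(A)|\ge-\delta.
\]
Averaging the first inequality gives $\wh c(\emptyset)\le0$, so the second says that $\|c\|_{[\eps]}\le\delta$. Take $P^-=f^{\le K}+c$. For $P^+$, subtract from $1$ the lower polynomial of $1-f$. The last assertion follows from $\|P^\pm\|_{[\eps]}\le\sqrt2+\delta\le2$.
\end{proof}

\subsection{Three applications}

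The first application shows that our condition is weak enough for Aaronson's original purpose.

\begin{corollary}[Signs of Gaussians]\label{cor:gauss}
Let $Z\in\mathbb{R}^n$ be a centered Gaussian vector with unit variances and all other covariances at most $\eta>0$ in absolute value. Then $(\sign Z_1,\dots,\sign Z_n)$ fools $\AC(S,d)$ with error $\eta\cdot(\log S)^{O(d)}$.
\end{corollary}

\begin{proof}
Let $\calD$ be the distribution of the signs, and let $|A|=k\le1/(2\eta)$. Subtracting $(1-k\eta)$ times the identity from the covariance matrix of $(Z_i)_{i\in A}$ leaves a diagonally dominant matrix. So for $i\in A$ we may write $Z_i=\sqrt{1-k\eta}\,G_i+Y_i$, where $G$ is standard Gaussian and $Y$ is an independent centered Gaussian vector with variances $k\eta$. Given $Y$, the signs are independent, and the $i$-th has mean at most $2|Y_i|$ in absolute value. H\"older's inequality and $\E|G_i|^k\le k^{k/2}$ give $|\wh\calD(A)|\le(2k\sqrt\eta)^k$.

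We may assume $\eta\le(\log S)^{-C'd}$ for a large constant $C'$, since otherwise the claim is trivial. Set $\delta=\eta$, $K=\lceil(\log S)^{Cd}\log(1/\eta)\rceil$ and $\eps=2K\sqrt\eta$. Then \eqref{eq:params} holds, $K\eta\le1/2$, and $\calD$ is $(K,\eps)$-decaying. Its level-one coefficients vanish, so Theorem~\ref{thm:general} and \eqref{eq:growth} bound the error by
\[
\eta+\sqrt2\max\{16\eta/p_0^2,\ (\eps/p_0)^3\}\le\eta\cdot(\log S)^{O(d)}.\qedhere
\]
\end{proof}

The Forrelation distribution of \cite{Aar10} is the case $Z=(G,HG)$, where $H$ is the normalized $N\times N$ Hadamard matrix and $\eta=N^{-1/2}$. So the lower bound behind the Raz--Tal separation can be obtained from low-order correlations alone, and for the unmodified distribution.

The usual analysis of the Nisan--Wigderson generator \cite{NW94} multiplies the error by the output length. Fefferman, Shaltiel, Umans and Viola \cite{FSUV13} studied when this loss can be avoided. Against circuits that see only the output, it can be avoided for every sufficiently resilient function, with no hardness assumption on that function.

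\begin{corollary}[Generators without a hybrid loss]
Let $\delta,K,\eps$ be as in Theorem~\ref{thm:main}. Let $I_1,\dots,I_n\subseteq[m]$ have size $\ell$ and pairwise intersections of size at most $b$. Suppose that $g:\bits^\ell\to\bits$ has mean at most $\eps$ in absolute value after any fixing of at most $bK$ inputs. Then for uniform $x\in\bits^m$, the string $\big(g((x_i)_{i\in I_j})\big)_{j\in[n]}$ fools $\AC(S,d)$ with error $\delta+\eps\cdot O(\log S)^{d-1}$.
\end{corollary}

\begin{proof}
Given $A$ with $|A|\le K$, condition on the seed bits that lie in at least two of the sets $I_j$, $j\in A$. This fixes at most $bK$ inputs of each of these outputs and makes the outputs independent. Their product therefore has mean at most $\eps^{|A|}$ in absolute value.
\end{proof}

For a matrix $w:X\times Y\to\bits$ and even $K$, the \emph{grid norm} (see \cite{Hat10,KLM24}) is
\[
\|w\|_{K,K}=\Big(\E\prod_{i,j\in[K]}w(x_i,y_j)\Big)^{1/K^2},
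\]
where the $x_i\in X$ and $y_j\in Y$ are independent and uniform. This one number certifies that random submatrices look uniform to $\AC$, even when they are far larger than $K\times K$.

\begin{corollary}[Random submatrices]
Let $\delta,K,\eps$ be as in Theorem~\ref{thm:main}, with $K$ even and $n=N^2$. If $\|w\|_{K,K}\le\eps$, then the random matrix $(w(x_i,y_j))_{i,j\in[N]}$ fools $\AC(S,d)$ with error $\delta+\eps\cdot O(\log S)^{d-1}$.
\end{corollary}

\begin{proof}
For any sign matrices $w_{ij}$, H\"older's inequality over $j$ and then over $i$ gives, as in \cite{Hat10},
\[
\Big|\E\prod_{i,j\in[K]}w_{ij}(x_i,y_j)\Big|
\le\prod_{j\in[K]}\Big(\E\prod_{i,l\in[K]}w_{ij}(x_i,y_l)\Big)^{1/K}
\le\prod_{i,j\in[K]}\|w_{ij}\|_{K,K}.
\]
After relabeling, any set $A$ of at most $K$ entries lies in $[K]\times[K]$. Take $w_{ij}=w$ for $(i,j)\in A$ and $w_{ij}=1$ otherwise. This shows that the random matrix is $(K,\eps)$-decaying.
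\end{proof}

It remains to prove Theorem~\ref{thm:general}.

\section{A low-degree approximator for circuits}\label{sec:approx}

\subsection{Tame functions and their basic properties}

Call $f:\bits^n\to\{0,1\}$ \emph{$p$-tame} if $\E_\rho[4^{\DT(f|_\rho)}]\le2$ for a $p$-random restriction $\rho$. By Fact~\ref{fact:switch}, every $f\in\AC(S,d)$ is $p$-tame for $0<p\le1/(8\lambda(S,d))$, because $\sum_{t\ge0}4^t8^{-t}=2$. Part~(a) below is the standard passage from switching to Fourier growth \cite{Man95,Tal17}.

\begin{lemma}\label{lem:tame}
Let $f$ be $p$-tame.
\begin{enumerate}
\item[(a)] $\|f\|_{[p]}\le\sqrt{2\E[f]}$.
\item[(b)] If $u:\bits^n\to\C^n$ satisfies $\|u(x)\|_\infty\le p$ for all $x$, then $\E_x|f(x+u(x))|^2\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\rho=(J,x)$, fix a decision tree for $f|_\rho$ of depth $t_\rho=\DT(f|_\rho)$ that repeats no variable on a path. The multilinear polynomial of $f|_\rho$, in variables $\xi_i$, is the sum over accepting leaves of the product of the factors $(1\pm\xi_i)/2$ along the path to the leaf.

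(a) Each such product has Fourier $\ell_1$ norm $1$, and there are at most $2^{t_\rho}\E[f|_\rho]$ accepting leaves. Also $\E_\rho[\wh{f|_\rho}(A)]=p^{|A|}\wh f(A)$. Hence, by Cauchy--Schwarz,
\[
\|f\|_{[p]}\le\E_\rho\big[2^{t_\rho}\E[f|_\rho]\big]
\le\Big(\E_\rho[4^{t_\rho}]\cdot\E_\rho\big[\E[f|_\rho]^2\big]\Big)^{1/2}
\le\sqrt{2\E[f]}.
\]

(b) Fix $x$ and write $u=u(x)$. The random vector $u_J/p$ has independent coordinates and mean $u$, so multilinearity gives $f(x+u)=\E_J[f(x+u_J/p)]$. The quantity inside the expectation is the polynomial of $f|_\rho$ evaluated at $\xi_i=x_i+u_i/p$ for $i\in J$. These values satisfy
\[
\Big|\frac{1+\xi_i}2\Big|+\Big|\frac{1-\xi_i}2\Big|\le1+\frac{|u_i|}p\le2.
\]
By induction on the tree, the absolute values of the leaf products sum to at most $2^{t_\rho}$. Therefore $|f(x+u)|^2\le\E_J[4^{t_\rho}]$, and we average over $x$.
\end{proof}

\subsection{The approximator}

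From here through Section~\ref{sec:complex}, fix $S_1$, $d_1$ and $0<p\le1/8$ such that
\begin{equation}\label{eq:p}
\text{every function in }\AC(2S_1+1,d_1+1)\text{ is $p$-tame.}
\end{equation}
Define the constants
\[
R=1+\frac p2,\qquad
\alpha=\artanh\frac1R=\frac12\ln\Big(1+\frac4p\Big)>1,\qquad
r=\tanh\frac{\pi^2\alpha}2,\qquad
L=\Big(\frac5p\Big)^5,
\]
and the maps
\[
\psi(\tau)=R\tanh(\alpha\sin\tau),\qquad
\varphi(u)=\psi\Big(\frac{\artanh u}{\pi\alpha}\Big).
\]

\begin{claim}\label{claim:maps}
These have the following properties.
\begin{enumerate}
\item[(a)] On the strip $|\Im\tau|\le1/(2\alpha)$, the map $\psi$ is holomorphic and $|\psi|\le R$. It sends the real line into $[-1,1]$.
\item[(b)] For $|u|<1$, the point $(\artanh u)/(\pi\alpha)$ has imaginary part less than $1/(4\alpha)$ in absolute value. The map $\varphi$ is holomorphic on $|u|<1$ and real on $(-1,1)$, with $\varphi(0)=0$ and $\varphi(r)=1$.
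\item[(c)] $1-r\ge1/L$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) On the strip, $|\Im(\alpha\sin\tau)|\le\alpha\sinh(1/(2\alpha))\le\sinh(1/2)<\pi/4$. For real $\xi,\eta$ with $|\eta|\le\pi/4$ we have
\[
|\tanh(\xi+i\eta)|^2=\frac{\cosh2\xi-\cos2\eta}{\cosh2\xi+\cos2\eta}\le1.
\]
For real $\tau$, the value $\psi(\tau)$ is real and $|\psi(\tau)|\le R\tanh\alpha=1$.

(b) The map $\artanh$ sends the unit disc onto the strip $|\Im|<\pi/4$. Also $\varphi(r)=\psi(\pi/2)=1$.

(c) We have $1-r=2/(e^{\pi^2\alpha}+1)\ge e^{-\pi^2\alpha}=(1+4/p)^{-\pi^2/2}\ge(p/5)^5$.
\end{proof}

For a real function $f$ on the cube, expand
\[
T_{\varphi(u)}f=\sum_k\varphi(u)^kf^{=k}=\sum_{j\ge0}u^jf_j\qquad(|u|<1).
\]
Each $f_j$ is real. It has degree at most $j$, because $\varphi^k$ vanishes to order at least $k$ at $0$. Setting $u=r$ gives the absolutely convergent expansion $f=\sum_jr^jf_j$. We define the remainder
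\[
\Delta_Nf=\sum_{j\ge N}r^jf_j.
\]
Thus $\Delta_0f=f$, and $f-\Delta_Nf$ is a real polynomial of degree less than $N$. This polynomial is our approximator.

\subsection{Towards Theorem~\ref{thm:general}: the remainder is negligible}

Given $\calD$ and $K$, write
\[
\Lambda_k(h)=\E_\calD[h^{=k}]=\sum_{|A|=k}\wh h(A)\wh\calD(A),\qquad
\Lambda(h)=\sum_{k=0}^K\Lambda_k(h).
\]

\begin{theorem}[Bound on the remainder]\label{thm:remainder}
Assume \eqref{eq:p}, and let $\calD$ be $(K,\eps)$-decaying with $\eps\le p^2/32$. For all $f,g\in\AC(S_1,d_1)$, all $q:\bits^n\to\mathbb{R}$ and all integers $N,N'\ge0$,
\[
\big|\Lambda(q\cdot\Delta_Nf\cdot\Delta_{N'}g)\big|\le4L^2\,\|q\|_{[1/p]}\,e^{-(N+N')/L}.
\]
\end{theorem}

\section{The interpolation argument: Proof of Theorem~\ref{thm:remainder}}

Fix $f,g,q$ and $\calD$ as in the theorem, and put
\[
W=\|q\|_{[1/p]},\qquad H_{z,w}=q\cdot T_zf\cdot T_wg.
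\]
Each $\Lambda_k(H_{z,w})$ is a polynomial in $z$ and $w$.

\begin{lemma}[Real noise rates]\label{lem:real}
For $z,w\in[-1,1]$ and $0\le k\le K$, we have $|\Lambda_k(H_{z,w})|\le2W(\eps/p)^k$.
\end{lemma}

\begin{proof}
Let $\sigma,\sigma'\in\bits^n$ have independent coordinates, of mean $z$ in $\sigma$ and of mean $w$ in $\sigma'$. Writing $\circ$ for the coordinatewise product, on the cube we have
\[
(T_zf\cdot T_wg)(x)=\E_{\sigma,\sigma'}\big[f(\sigma\circ x)\,g(\sigma'\circ x)\big].
\]
This is an average of functions in $\AC(2S_1+1,d_1+1)$. Lemma~\ref{lem:tame}(a) and \eqref{eq:mult} give $\|H_{z,w}\|_{[p]}\le2W$. By the decay of $\calD$, we have $|\Lambda_k(H_{z,w})|\le(\eps/p)^k\|H_{z,w}\|_{[p]}$.
\end{proof}

The next lemma is the key estimate. We prove it in Section~\ref{sec:complex}.

\begin{lemma}[Complex noise rates]\label{lem:complex}
For $z,w\in\C$ with $|z|,|w|\le R$, every $k\ge0$ and every $y\in\bits^n$,
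\[
|H_{z,w}^{=k}(y)|\le2W(8/p)^k.
\]
Consequently $|\Lambda_k(H_{z,w})|\le2W(8/p)^k$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:remainder} assuming Lemma~\ref{lem:complex}]
Fix $k\le K$ and $\tau,\tau'\in\C$ with $|\Im\tau|,|\Im\tau'|\le1/(4\alpha)$. On the strip $0\le\Im\zeta\le1$, define
\[
z(\zeta)=\psi(\Re\tau+2\zeta\Im\tau),\qquad
w(\zeta)=\psi(\Re\tau'+2\zeta\Im\tau'),\qquad
\Phi(\zeta)=\Lambda_k(H_{z(\zeta),w(\zeta)}).
\]
Both arguments of $\psi$ stay in the strip of Claim~\ref{claim:maps}(a). Hence $\Phi$ is holomorphic, and Lemma~\ref{lem:complex} bounds it by $2W(8/p)^k$ throughout. When $\zeta$ is real, $z(\zeta)$ and $w(\zeta)$ lie in $[-1,1]$, so Lemma~\ref{lem:real} bounds it by $2W(\eps/p)^k$. Hadamard's three-lines theorem at $\zeta=i/2$ gives
\[
\big|\Lambda_k(H_{\psi(\tau),\psi(\tau')})\big|\le2W\Big(\frac{8\eps}{p^2}\Big)^{k/2}\le2W\cdot2^{-k}.
\]
Summing over $k\le K$ and using Claim~\ref{claim:maps}(b), we find that the holomorphic function
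\[
(u,u')\longmapsto\Lambda(H_{\varphi(u),\varphi(u')})=\sum_{j,j'\ge0}u^j(u')^{j'}\,\Lambda(q\cdot f_j\cdot g_{j'})
\]
is bounded by $4W$ for $|u|,|u'|<1$. Cauchy's estimate now gives $|\Lambda(q\cdot f_j\cdot g_{j'})|\le4W$ for all $j,j'$. Therefore, by Claim~\ref{claim:maps}(c),
\[
\big|\Lambda(q\cdot\Delta_Nf\cdot\Delta_{N'}g)\big|
\le4W\sum_{j\ge N}\sum_{j'\ge N'}r^{j+j'}
=\frac{4W\,r^{N+N'}}{(1-r)^2}
\le4WL^2e^{-(N+N')/L}.\qedhere
\]
\end{proof}

\section{Complex noise rates: Proof of Lemma~\ref{lem:complex}}\label{sec:complex}

The value $H_{z,w}^{=k}(y)$ is the coefficient of $s^k$ in the polynomial $s\mapsto H_{z,w}(sy)$. We will bound this polynomial on a small complex disc.

\subsection{A coupling that splits the bias}

For $\mu\in[-1,1]^n$, the value $(F\cdot G)(\mu)$ is the expectation of $F\cdot G$ on independent bits with means $\mu_i$. The following identity rewrites it in terms of unbiased bits. It holds for complex $\mu$ as well, and it allows an extra character as a factor.

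\begin{claim}\label{claim:coupling}
Let $F,G:\bits^n\to\C$, $V\subseteq[n]$ and $\mu\in\C^n$. Let $x\in\bits^n$ be uniform, let $I$ be an independent uniformly random subset of $[n]\setminus V$, and let $I'=[n]\setminus(V\cup I)$. Then
\[
(\chi_V\cdot F\cdot G)(\mu)=\E_{x,I}\Big[F(x+2\mu_I)\,G(x+2\mu_{I'})\prod_{i\in V}(x_i+\mu_i)\Big].
\]
\end{claim}

\begin{proof}
Both sides are bilinear in $(F,G)$, so we may take $F=\chi_A$ and $G=\chi_B$. Both sides then factor over the coordinates. On the left, coordinate $i$ contributes $\mu_i$ if it lies in an odd number of the sets $A,B,V$, and it contributes $1$ otherwise. We check that the same holds on the right.

Suppose $i\notin V$. Put $X=x_i+2\mu_i\mathbf 1[i\in I]$ and $X'=x_i+2\mu_i\mathbf 1[i\in I']$. Then $\E[X]=\E[X']=\mu_i$. Exactly one of the two indicators is nonzero, so $XX'=1+2\mu_ix_i$ and $\E[XX']=1$. These are the required values.

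Suppose $i\in V$, and let $c$ be the number of the sets $A,B$ that contain $i$. The contribution is $\E[x_i^c(x_i+\mu_i)]$. This is $\mu_i$ for even $c$ and $1$ for odd $c$, as required.
\end{proof}

\subsection{Applying Parseval's identity}

\begin{claim}\label{claim:l2}
If $f$ is $p$-tame, $|z|\le R$, and $v\in\C^n$ is a fixed vector with $\|v\|_\infty\le p/2$, then $\E_x|f(zx+v)|^2\le2$.
\end{claim}

\begin{proof}
Write $f(\xi+v)=\sum_Ac_A\chi_A(\xi)$ as a multilinear polynomial in $\xi$. By Parseval's identity,
\[
\E_x|f(zx+v)|^2=\sum_A|c_A|^2|z|^{2|A|}\le\sum_A|c_A|^2R^{2|A|}=\E_x|f(Rx+v)|^2.
\]
Now apply Lemma~\ref{lem:tame}(b) with $u(x)=(p/2)x+v$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:complex}]
Let $s\in\C$ with $|s|\le p/8$, and put $\mu=sy$. Apply Claim~\ref{claim:coupling} with $F=T_zf$ and $G=T_wg$. Since $|x_i+\mu_i|\le2\le1/p$, we get
\[
\big|(\chi_V\cdot T_zf\cdot T_wg)(\mu)\big|
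\le p^{-|V|}\,\E_I\,\E_x\big[\,|f(zx+2z\mu_I)|\cdot|g(wx+2w\mu_{I'})|\,\big].
\]
For fixed $I$, the vectors $2z\mu_I$ and $2w\mu_{I'}$ do not depend on $x$, and their entries have absolute value at most $2R\cdot p/8\le p/2$. By Cauchy--Schwarz and Claim~\ref{claim:l2}, the inner expectation is at most $2$. Multiplying by $|\wh q(V)|$ and summing over $V$ gives
\[
|H_{z,w}(sy)|\le2W\qquad\text{for all }|s|\le p/8.
\]
Cauchy's estimate for the coefficient of $s^k$ yields $|H_{z,w}^{=k}(y)|\le2W(8/p)^k$. Averaging over $y\sim\calD$ gives the bound on $\Lambda_k(H_{z,w})$.
\end{proof}

\section{Proving Theorem~\ref{thm:general} using Theorem~\ref{thm:remainder}}

We now follow Braverman's construction \cite{Bra10}, using the approximator of Section~\ref{sec:approx}. If $\log(1/\delta)\ge n$, then $K\ge n$ and $f^{\le K}=f$, so there is nothing to prove. Assume that $\log(1/\delta)<n\le S$.

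\pparagraph{Choosing the parameters.} Apply Fact~\ref{fact:ppw} with $\beta=\delta^2/64$. By averaging, we can fix an outcome $(q,\Err)$ with
\begin{equation}\label{eq:err}
\E_\calD[\Err]+\E[\Err]\le2\beta.
\end{equation}
Put $\Ok=1-\Err$ and $g=f\cdot\Ok$. The functions $1$, $\Ok$, $g$ and $f\cdot\Err$ all lie in $\AC(S_1,d_1)$, where $S_1=S^{O(1)}$ and $d_1=d+O(1)$. Take $p=1/(8\lambda(2S_1+1,d_1+1))$. Then \eqref{eq:p} holds, and $1/p$ and $L$ are both $(\log S)^{O(d)}$. For large enough $C$, condition \eqref{eq:params} gives $\eps\le p^2/32$.

Let $W=\|q\|_{[1/p]}$. The polynomial $q$ has at most $(n+1)^{\deg q}$ nonzero Fourier coefficients, each at most $\max_x|q(x)|$ in absolute value. Hence $\ln(W+2)\le(\log S)^{O(d)}\log(1/\delta)$. Set
\[
N=\Big\lceil L\ln\frac{8L^2(W+2)^2}{\delta}\Big\rceil\le(\log S)^{O(d)}\log(1/\delta).
\]

\pparagraph{The polynomial.} Define
\[
\Delta=\Delta_N\Ok,\qquad Q=q\cdot(\Ok-\Delta),\qquad P=1-(1-Q)^2.
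\]
The polynomial $P$ is real and has degree at most $2(\deg q+N)$. This is at most $K$ for large enough $C$, so $\E_\calD[P]=\Lambda(P)$. On the cube we have $P\le1$. If $f(x)=\Err(x)=0$, then $q(x)=0$ and so $P(x)=0$. Thus $P\le f+\Err$ on the cube, and \eqref{eq:err} gives
\begin{equation}\label{eq:one}
\E_\calD[f]\ge\Lambda(P)-2\beta\ge\Lambda(P)-\delta/4.
\end{equation}

\pparagraph{Evaluating $\Lambda(P)$.} On the cube we have $q\cdot\Ok=g$ and $g^2=g\cdot q=g$. Therefore $Q=g-q\Delta$, and
\[
P=2Q-Q^2=g+2g\Delta-2q\Delta-q^2\Delta^2.
\]
The three products in this expression have the form required by Theorem~\ref{thm:remainder}:
\[
g\Delta=1\cdot\Delta_N\Ok\cdot\Delta_0g,\qquad
q\Delta=q\cdot\Delta_N\Ok\cdot\Delta_01,\qquad
q^2\Delta^2=q^2\cdot\Delta_N\Ok\cdot\Delta_N\Ok.
\]
By \eqref{eq:mult} we have $\|q^2\|_{[1/p]}\le W^2$. The theorem and the choice of $N$ give
\begin{equation}\label{eq:two}
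|\Lambda(P)-\Lambda(g)|\le4L^2e^{-N/L}(2+2W+W^2)\le\delta/2.
\end{equation}
Finally, $f-g=f\cdot\Err$ is $p$-tame and $\eps\le p$. By Lemma~\ref{lem:tame}(a) and \eqref{eq:err},
\begin{equation}\label{eq:three}
|\Lambda(f)-\Lambda(g)|\le\|f\cdot\Err\|_{[p]}\le\sqrt{4\beta}=\delta/4.
\end{equation}

Together, \eqref{eq:one}, \eqref{eq:two} and \eqref{eq:three} give $\E_\calD[f]\ge\Lambda(f)-\delta$. The same argument applies to $1-f\in\AC(S,d)$, and since $\Lambda(1)=1$ it gives $\E_\calD[f]\le\Lambda(f)+\delta$. As $\Lambda(f)=\E_\calD[f^{\le K}]$, Theorem~\ref{thm:general} follows. \qed

\end{document}
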